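\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\slashed{D}}
\newcommand{\rd}{{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Spinorial Hardy inequalities and their stability]{Sharp spinorial Hardy inequalities for general charge distributions and their stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V=\frac{n-1}{2}\,\mu*|x|^{-1}$ be the Coulomb potential of an arbitrary probability measure $\mu$ on $\R^n$, $n\ge3$. For $0<\nu<1$ and $\lambda=\sqrt{1-\nu^2}$ we prove the sharp inequality
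\[
\int\frac{|\D\varphi|^2}{1+\lambda+\nu V}+\int(1-\lambda-\nu V)|\varphi|^2\ge0 .
\]
Equality holds for $\varphi\ne0$ only if $\mu$ is a point mass and $\varphi$ is its ground state, and we refine the inequality by a stability term. As a limit we obtain the sharp scale invariant inequality
\[
\int V^{-1}|\D\varphi|^2\ge\int V|\varphi|^2 .
\]
For $n=3$ this proves two conjectures of Esteban, Lewin and S\'er\'e: the critical total charge of the Dirac--Coulomb operator is $1$, and below it the point nucleus minimizes the lowest eigenvalue among all charge distributions. The eigenvalue inequality comes with a remainder whose exponent is optimal for $n=3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a positive function $V$ on $\R^n$ we define
\[
\Lambda(V)^2:=\inf_{\varphi\ne0}\frac{\int V^{-1}|\D\varphi|^2}{\int V|\varphi|^2},
\]
where $\D$ is the Euclidean Dirac operator and $\varphi$ runs over test spinors. By conformal covariance, $\Lambda(V)$ measures the spectral gap of the Dirac operator of the metric $V^2g_{\R^n}$. The sharp spinorial Sobolev inequality of Hijazi \cite{Hi}, B\"ar \cite{Ba} and Ammann \cite{Am} is equivalent to
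\begin{equation}\label{sob}
\Lambda(V)\,\|V\|_{L^n}\ge\frac n2\,|\Sp^n|^{1/n}.
\end{equation}
Thus the round sphere has the smallest gap at fixed volume. Wang and Zhang \cite{WZ1} proved that the Sobolev inequality is stable in the sense of Bianchi and Egnell \cite{BE}. For related sharp inequalities and criteria for zero modes see \cite{FL,Se,WZ2}.

The potentials that matter most for a relativistic electron are out of reach of \eqref{sob}. For a Borel probability measure $\mu$ on $\R^n$ put
\[
V_\mu(x):=\frac{n-1}{2}\int\frac{\rd\mu(a)}{|x-a|}.
\]
For $n=3$, $\nu V_\mu$ is the Coulomb potential of a nuclear charge distribution of total charge $\nu$. It never belongs to $L^n$, and the natural normalization is now the charge instead of the volume. If $\mu$ is a point mass, the metric $V_\mu^2g_{\R^n}$ is a cylinder and $\Lambda(V_\mu)=1$. This paper is concerned with the following question.

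\medskip
{\it Is the point charge extremal for the Dirac operator among all distributions of the same total charge, and must an almost extremal distribution be close to a point charge?}
\medskip

We show that the answer to both parts is yes. Let $0<\nu<1$ and set
\[
\lambda:=\sqrt{1-\nu^2},\qquad s:=\frac{n-1}{2}(1-\lambda),\qquad u(x):=|x|^{-s}e^{-\nu|x|}.
\]
Let $\mathcal M_a$ be the space of all $u(\cdot-a)\xi$ with $\xi$ a constant spinor. These are the upper components of the ground states of a point charge at $a$.

\begin{theorem}\label{main}
Let $n\ge3$ and $0<\nu<1$. There is ${\bf c}_H>0$, depending only on $n$ and $\nu$, such that for every probability measure $\mu$ and every $\varphi\in H^{1/2}$ with $\D\varphi\in L^1_{\rm loc}$,
\begin{equation}\label{hardy}
\int\frac{|\D\varphi|^2}{1+\lambda+\nu V_\mu}+\int(1-\lambda-\nu V_\mu)|\varphi|^2
\ \ge\ {\bf c}_H\int\inf_{\phi\in\mathcal M_a}\|\varphi-\phi\|_{H^{1/2}}^2\,\rd\mu(a).
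\end{equation}
For $\varphi\neq0$ the left-hand side vanishes if and only if $\mu=\delta_a$ and $\varphi\in\mathcal M_a$ for some $a\in\R^n$.
\end{theorem}

Letting $\nu\to1$ and rescaling gives the Coulomb counterpart of \eqref{sob}, namely $\Lambda(V_\mu)\ge1$.

\begin{corollary}\label{massless}
For $n\ge3$ and all $\mu$, $\varphi$ as in Theorem \ref{main},
\begin{equation}\label{hardy0}
\int\frac{|\D\varphi|^2}{V_\mu}\ge\int V_\mu|\varphi|^2,
\end{equation}
and the constant $1$ is sharp. In particular, if a matrix potential $W$ satisfies $|W|\le\nu V_\mu$ with $\nu<1$, then $\D\varphi=W\varphi$ has no nonzero solution in $H^{1/2}$.
\end{corollary}

Our main application concerns the Dirac--Coulomb operator
\[
H=\begin{pmatrix}1-\nu V_\mu&\D\\ \D&-1-\nu V_\mu\end{pmatrix}.
\]
It is not bounded below. Its ground state energy is given by Talman's min-max \cite{Ta}
\begin{equation}\label{minmax}
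\lambda_1(\nu,\mu):=\inf_{0\ne\varphi\in H^{1/2}}\ \sup_{\chi\in H^{1/2}}\frac{\la\Psi,H\Psi\ra}{\|\Psi\|_2^2},\qquad\Psi=(\varphi,\chi).
\end{equation}
Indeed, for $n=3$ and $\nu<1$, Esteban, Lewin and S\'er\'e \cite{ELS1} showed that $H$ has a unique self-adjoint realization with domain in $H^{1/2}$, and that $\lambda_1$ is its lowest eigenvalue in $(-1,1)$ whenever $\lambda_1$ lies in this interval. Our proofs do not use these facts.

\begin{theorem}\label{eigen}
Let $n\ge3$ and $0<\nu<1$. There is ${\bf c}'_H>0$, depending only on $n$ and $\nu$, such that for every probability measure $\mu$,
\begin{equation}\label{eig}
\lambda_1(\nu,\mu)\ge\sqrt{1-\nu^2}+{\bf c}'_H\iint\min\{|a-b|,1\}^{\min\{(n-1)\lambda,\,2\}}\,\rd\mu(a)\,\rd\mu(b).
\end{equation}
One has $\lambda_1(\nu,\mu)=\sqrt{1-\nu^2}$ if and only if $\mu$ is a point mass. Every eigenvalue $E>-1$ of $H$ with an eigenfunction in $H^{1/2}$ satisfies $E\ge\lambda_1(\nu,\mu)$. For $n=3$ the exponent $2\lambda$ in \eqref{eig} cannot be lowered.
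\end{theorem}

For $n=3$, inequality \eqref{hardy0} and the bound $\lambda_1\ge\sqrt{1-\nu^2}$ were conjectured in \cite{ELS2}; see also the open problem article \cite{ELS3}. The first says that the critical charge $\nu_1$, below which no distribution can pull the lowest eigenvalue into the negative continuum, equals $1$. The second says that the point nucleus binds an electron most strongly. It was shown in \cite{ELS2}, using an inequality of Tix \cite{Ti}, that
\[
\nu_1\ge\frac{2}{\pi/2+2/\pi}\approx0.906,
\]
and that for $\nu<\nu_1$ there is an optimal measure, concentrated on a compact set of Lebesgue measure zero. To our knowledge both conjectures have remained open. For a single point charge, the nonnegativity of the left-hand side of \eqref{hardy} is due to Dolbeault, Esteban and S\'er\'e \cite{DES}; see also \cite{DELV}.

For Schr\"odinger operators the corresponding statement is immediate, because the lowest eigenvalue is concave in $\mu$. The left-hand side of \eqref{hardy} is instead \emph{convex} in $\mu$, so averaging the one-centre inequality goes in the wrong direction. Hijazi's method does not give the sharp constant either, since the cylinder has no Killing spinors.

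We overcome this difficulty by an operator inequality on a single momentum shell. Let $\mathfrak h=L^2(\Sp^{n-1};\C^N)$, with normalized measure $\rd\omega$, and let $R$ be multiplication by the symbol $\sigma\cdot\omega$ of $\D$. For $p>0$ and $a\in\R^n$ put
\begin{equation}\label{Pi}
e_a(\omega):=e^{-ip\,a\cdot\omega},\qquad\Pi_a\phi:=e_a\int\overline{e_a}\,\phi\,\rd\omega,\qquad\Pi:=\int\Pi_a\,\rd\mu(a).
\end{equation}
So $\Pi_a$ is the projection onto the $s$-wave about $a$ at momentum $p$.

\begin{proposition}\label{key}
Let $T\ge1$ and $0\le\rho\le1/T$, and assume $T-1\le n(1-\rho)$. Then for every probability measure $\mu$ and every $p>0$,
\begin{equation}\label{keyineq}
R\,\big(1+(T-1)\Pi\big)^{-1}R\ \ge\ \Pi+\rho\,(1-\Pi)\qquad\text{on }\mathfrak h.
\end{equation}
\end{proposition}

Here is how it is used, in the case of \eqref{hardy0} with $n=3$. The sharp Kato inequalities for $s$-waves and for higher waves are linear in the potential. They can therefore be averaged over the centre, which gives
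\[
V_\mu\le pB,\qquad B:=\tfrac\pi2\,\Pi+\tfrac2\pi\,(1-\Pi).
\]
Both $pB$ and $\D=pR$ act separately on each shell, so it is enough to show $RB^{-1}R\ge B$. This is \eqref{keyineq} with $T=1/\rho=\pi^2/4$, and the hypothesis holds because $\pi^2/4<3$. For \eqref{hardy} we replace two of the Kato bounds by Schur bounds built from the ground state, so that nothing is lost for a point charge. A Riccati equation then lets us check the hypothesis of Proposition \ref{key} on every shell. The terms discarded along the way give the stability remainder.

Schur tests and ground state representations in momentum space are classical tools for one centre; see \cite{EPS,Ti,FLS}. M\"uller \cite{Mu} chose the lower component channel by channel in his treatment of one centre. The new ingredients are the averaged projection $\Pi$ and Proposition \ref{key}. We leave open the case $n=2$, where the hypothesis of Proposition \ref{key} fails. Our constant ${\bf c}_H$ is not uniform as $\nu\to1$.

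\medskip
\noindent{\it Plan of the paper.} Section 2 recalls the Coulomb potential in momentum space and the ground state of a point charge. Section 3 proves Proposition \ref{key} and verifies its hypothesis. Theorem \ref{main} and Corollary \ref{massless} are proved in Section 4, and Theorem \ref{eigen} in Section 5. Appendix A contains a Poincar\'e inequality needed for the remainder term.

\section{Preliminaries}

\subsection{The Dirac operator in momentum space}
Let $\sigma_1,\dots,\sigma_n$ be Hermitian $N\times N$ matrices with $\sigma_j\sigma_k+\sigma_k\sigma_j=2\delta_{jk}$, and let $\D=-i\sigma\cdot\nabla$. We write $\la\cdot,\cdot\ra$ for the real part of a Hermitian product. Constants implicit in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $n$ and $\nu$. We abbreviate $V=V_\mu$ and $v(x)=\frac{n-1}{2|x|}$.

For a spinor field $\varphi$ with unitary Fourier transform $\hat\varphi$, define $\varphi_p\in\mathfrak h$ by $\varphi_p(\omega)=|\Sp^{n-1}|^{1/2}\hat\varphi(p\omega)$. With $\rd\tau=p^{n-1}\rd p$,
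\[
\|\varphi\|_2^2=\int\|\varphi_p\|^2\rd\tau,\qquad\|\varphi\|_{H^{1/2}}^2:=\int(1+p)\|\varphi_p\|^2\rd\tau,\qquad(\D\varphi)_p=pR\varphi_p .
\]
Note that $R=R^*=R^{-1}$, and that translation by $a$ multiplies $\varphi_p$ by $e_a$.

\subsection{Partial waves of the Coulomb potential}
The Fourier transform of $v$ is a positive multiple of $|k|^{1-n}$. Let $\varphi_p^\ell$ be the component of $\varphi_p$ in the spherical harmonics of degree $\ell$. The Funk--Hecke formula gives
\begin{equation}\label{pw}
\int v|\varphi|^2=\sum_{\ell\ge0}\iint Q_\ell(p,q)\la\varphi_p^\ell,\varphi_q^\ell\ra\,\rd\tau(p)\,\rd\tau(q),
\end{equation}
with symmetric kernels satisfying
\begin{equation}\label{Q}
Q_0\ge Q_1\ge Q_2\ge\dots>0,\qquad Q_0(p,q)\gtrsim(p+q)^{1-n}.
\end{equation}
The last bound holds because $Q_0$ is a multiple of the mean of $|p\omega-q\omega'|^{1-n}$. For the monotonicity, write this kernel as a positive superposition of the kernels $e^{r\omega\cdot\omega'}$, $r>0$. The eigenvalue of the latter in degree $\ell$ is $\Gamma(\frac n2)(2/r)^{n/2-1}$ times the modified Bessel function of order $\ell+\frac n2-1$ at $r$, which is positive and decreasing in $\ell$.

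For a positive function $w$ let $Q_\ell w(p)=\int Q_\ell(p,q)w(q)\rd\tau(q)$. Expanding the square gives
\begin{equation}\label{schur}
\iint Q_\ell\,\la\phi(p),\phi(q)\ra\,\rd\tau\rd\tau=\int\frac{Q_\ell w}{w}|\phi|^2\rd\tau-\frac12\iint Q_\ell\,w(p)w(q)\Big|\frac{\phi(p)}{w(p)}-\frac{\phi(q)}{w(q)}\Big|^2\rd\tau\rd\tau,
\end{equation}
whenever the first integral on the right is finite. For $w=p^{-(n+1)/2}$, the formula for the Fourier transform of homogeneous functions gives the classical constants (see \cite{He,Ya})
\begin{equation}\label{cl}
\frac{Q_\ell w}{w}=c_\ell\,p,\qquad c_\ell=\frac{n-1}{4}\,\frac{\Gamma(\frac\ell2+\frac{n-1}4)^2}{\Gamma(\frac\ell2+\frac{n+1}4)^2}.
\end{equation}
The functional equation and the strict log-convexity of $\Gamma$ yield
\begin{equation}\label{c0}
c_0c_1=1,\qquad1<c_0\le\frac{n+1}{n-1},\qquad c_0=\frac\pi2\ \text{ if }n=3.
\end{equation}
In particular $\int V|\varphi|^2\le c_0\|\varphi\|_{H^{1/2}}^2$ for every $\mu$. Hence the quadratic form of $H-E$,
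\[
\mathcal H_E(\varphi,\chi):=2\la\chi,\D\varphi\ra+\int(1-E-\nu V)|\varphi|^2-\int(1+E+\nu V)|\chi|^2,
\]
is continuous on $H^{1/2}\times H^{1/2}$.

\subsection{The ground state of a point charge}
Put $m=\frac{\nu}{1+\lambda}=\frac{1-\lambda}{\nu}$ and $\gamma=\frac{n-1}{2}\lambda$, so that $s+\gamma=\frac{n-1}2$. For a constant spinor $\xi$ let
\[
\varphi^0=u\,\xi,\qquad\chi^0=im\,u\,\frac{\sigma\cdot x}{|x|}\,\xi .
\]
Since $u'=-(\nu+s/|x|)u$, direct differentiation gives
\begin{equation}\label{gs}
\D\varphi^0=(1+\lambda+\nu v)\chi^0,\qquad\D\chi^0=(\nu v-1+\lambda)\varphi^0 .
\end{equation}
These identities hold in distributions, because $s<n-1$.

The Fourier transform of $e^{-\kappa|x|}/|x|$ is a multiple of $(\kappa^2+p^2)^{-(n-1)/2}$, and $|x|^{-s}=\Gamma(s)^{-1}\int_0^\infty t^{s-1}e^{-t|x|}\rd t$. So the transform of $|x|^{-s-1}e^{-\kappa|x|}$ is a multiple of
\[
\int_0^\infty t^{s-1}\big((\kappa+t)^2+p^2\big)^{-(n-1)/2}\rd t .
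\]
Differentiate in $\kappa$ and in $p$, and set $\kappa=\nu$. Up to a common positive factor this gives $\varphi^0_p=f(p)\xi$ and $\chi^0_p=m\,g(p)R\xi$, where
\[
f(p)=p^{s-n}I_1(\nu/p),\qquad g(p)=p^{s-n}I_0(\nu/p),\qquad
I_j(y):=\int_0^\infty\frac{(y+t)^j\,t^{s-1}\,\rd t}{(1+(y+t)^2)^{(n+1)/2}} .
\]
We write
\[
y=\nu/p,\qquad z=z(y):=I_1(y)/I_0(y)=f/g .
\]
The functions $I_0,I_1$ are positive and smooth on $[0,\infty)$. The substitution $t\to yt$ shows that $I_j(y)\sim B(s,n+1-j-s)\,y^{j+s-n-1}$ as $y\to\infty$, where $B$ is the Beta function. Therefore
\begin{equation}\label{asy}
f\asymp(1+p)^{s-n},\qquad z\asymp1+y,\qquad\lim_{y\to\infty}\frac zy=\frac{n}{n-s}>1 .
\end{equation}
Since $\gamma>0$, it follows that $\varphi^0,\chi^0\in H^{1/2}$.

As $\xi$ has degree $0$ and $R\xi$ has degree $1$, the equations \eqref{gs} become
\begin{equation}\label{ab1}
\alpha_0:=\frac1p\Big(\nu\frac{Q_0f}{f}-1+\lambda\Big)=\frac mz,\qquad
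\beta_1:=\frac1p\Big(\nu\frac{Q_1g}{g}+1+\lambda\Big)=\frac zm .
\end{equation}
In particular $\alpha_0\beta_1=1$, and $Q_0f/f$ and $Q_1g/g$ are $\lesssim1+p$. For the remaining waves we use \eqref{cl} and set
\begin{equation}\label{ab2}
\alpha_1:=\frac{\nu c_1p-1+\lambda}{p}=m\big((1+\lambda)c_1-y\big),\qquad
\beta_0:=\frac{\nu c_0p+1+\lambda}{p}=\frac{(1-\lambda)c_0+y}{m}.
\end{equation}

\section{Estimates on a momentum shell}

\subsection{Proof of Proposition \ref{key}}
Define $S:L^2(\mu;\C^N)\to\mathfrak h$ by $S\eta=\int e_a\,\eta(a)\,\rd\mu(a)$. Then $\Pi=SS^*$. Put $M=S^*S$ and $X=S^*RS$.

\begin{lemma}\label{bessel}
We have $0\le M\le1$. With $\|\eta\|_*^2:=\la\eta,(1-M)\eta\ra$,
\[
\sqrt n\,\la\eta,X\zeta\ra\le\|\eta\|_*\|\zeta\|_*\qquad\text{for all }\eta,\zeta\in L^2(\mu;\C^N).
\]
\end{lemma}

\begin{proof}
Write $p(a-b)=re$ with $r\ge0$ and $|e|=1$. The operator $M\pm\sqrt nX$ has the kernel
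\[
\int e^{ir\,e\cdot\omega}(1\pm\sqrt n\,\sigma\cdot\omega)\,\rd\omega=j_0(r)\pm i\sqrt n\,j_1(r)\,\sigma\cdot e,
\]
where $j_0(r)=\int\cos(r\omega_1)\rd\omega$ and $j_1(r)=\int\omega_1\sin(r\omega_1)\rd\omega$. The norm of this matrix is $(j_0^2+nj_1^2)^{1/2}$. Since $\int\omega_1^2\,\rd\omega=1/n$, the Cauchy--Schwarz inequality gives
\[
j_0^2+nj_1^2\le\int\cos^2(r\omega_1)\,\rd\omega+\int\sin^2(r\omega_1)\,\rd\omega=1 .
\]
As $\mu$ is a probability measure, $\|M\pm\sqrt nX\|\le1$. Thus $\pm\sqrt nX\le1-M$, and in particular $M\le1$. Polarization gives $2\sqrt n\la\eta,X\zeta\ra\le\|\eta\|_*^2+\|\zeta\|_*^2$. The claim follows on replacing $(\eta,\zeta)$ by $(\kappa\eta,\zeta/\kappa)$ and optimizing in $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $t=T-1$. Since $(1+tSS^*)^{-1}=1-tS(1+tM)^{-1}S^*$, inequality \eqref{keyineq} reads $LL^*\le1-\rho$, where
\[
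L(\eta,\zeta'):=\sqrt{1-\rho}\,S\eta+\sqrt t\,RS(1+tM)^{-1/2}\zeta' .
\]
This is equivalent to $L^*L\le1-\rho$. Substituting $\zeta'=(1+tM)^{1/2}\zeta$, we must show that
\[
(1-\rho)\la\eta,M\eta\ra+2\sqrt{(1-\rho)t}\,\la\eta,X\zeta\ra+t\la\zeta,M\zeta\ra\le(1-\rho)\big(\|\eta\|^2+\|\zeta\|^2+t\la\zeta,M\zeta\ra\big),
\]
that is,
\begin{equation}\label{toshow}
2\sqrt{(1-\rho)t}\,\la\eta,X\zeta\ra\le(1-\rho)\|\eta\|_*^2+\la\zeta,(1-\rho-\rho tM)\zeta\ra .
\end{equation}
The assumption $\rho T\le1$ means $\rho t\le1-\rho$. So the right-hand side of \eqref{toshow} is at least $(1-\rho)(\|\eta\|_*^2+\|\zeta\|_*^2)$. By Lemma \ref{bessel} and $t\le n(1-\rho)$, the left-hand side is at most $2(1-\rho)\|\eta\|_*\|\zeta\|_*$.
\end{proof}

\subsection{The ratio of the two components}
To apply Proposition \ref{key} we need bounds on $z$ from both sides.

\begin{lemma}\label{ratio}
For all $y\ge0$,
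\begin{align}
&(1+\lambda)z^2-2yz\le1-\lambda,\label{zup}\\
&z\ge y+h_0,\qquad\text{where } h_0:=\frac{2s}{\sqrt{(n+1)^2-4s}}.\label{zlow}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathbb E$ denote the mean with respect to the density proportional to $t^{s-1}(1+Y^2)^{-(n+1)/2}$ on $t>0$, where $Y=y+t$. Then $z=\mathbb EY$. Integrating the $t$-derivative of $t^s(1+Y^2)^{-(n-1)/2}$ over $(0,\infty)$ gives $s\,\mathbb E(1+Y^2)=(n-1)\mathbb E(tY)$. Hence
\[
(n-1-s)\,\mathbb EY^2=s+(n-1)yz .
\]
Divide by $\frac{n-1}2$ and use $\mathbb EY^2\ge z^2$ to obtain \eqref{zup}.

For \eqref{zlow}, let $\phi(Y)=(1+Y^2)^{-(n+1)/2}$. For $\psi=\phi$ and $\psi=Y\phi$, write $y=Y-t$ and integrate by parts:
\[
y\,\frac{\rd}{\rd y}\int_0^\infty t^{s-1}\psi(Y)\,\rd t=\int_0^\infty t^{s-1}(Y\psi'+s\psi)\,\rd t .
\]
Using $(1+Y^2)\phi'=-(n+1)Y\phi$, the two choices give
\[
yI_0'=I_1'-(1-s)I_0,\qquad yI_1'=-I_0'-(n-s)I_1 .
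\]
Solving for $I_0'$ and $I_1'$, we find
\[
(1+y^2)z'=1-s-(n-1)yz+(n-s)z^2 .
\]
So the positive function $h=z-y$ satisfies
\[
(1+y^2)h'=-s-sy^2+(n+1-2s)yh+(n-s)h^2\le-s+\frac{(n+1)^2-4s}{4s}\,h^2=s\Big(\frac{h^2}{h_0^2}-1\Big),
\]
where we maximized the quadratic polynomial in $y$. If $h<h_0$ at some point, then $h$ decreases from there on. This is impossible, because $h\to\infty$ by \eqref{asy}.
\end{proof}

\begin{proposition}\label{shell}
Let $T=T(p):=\max\{1,\beta_0/\beta_1\}$, and define on $\mathfrak h$
\[
\mathcal A:=\alpha_0\Pi+\alpha_1(1-\Pi),\qquad\mathcal B:=\beta_1\big(1+(T-1)\Pi\big).
\]
There is $c>0$, depending only on $n$ and $\nu$, such that for all $p>0$ and all $\mu$,
\[
p\,(R\mathcal B^{-1}R-\mathcal A)\ge c\,(1+p)(1-\Pi).
\]
\end{proposition}

\begin{proof}
We first bound the products $\alpha_1\beta_0$ and $\alpha_1\beta_1$. Put $\theta_0:=1-\lambda^2(1-c_1^2)<1$. By \eqref{ab2}, $c_0c_1=1$ and $c_0\ge c_1$,
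\[
\alpha_1\beta_0=1-\lambda^2+\big((1+\lambda)c_1-(1-\lambda)c_0\big)y-y^2\le1-\lambda^2+2\lambda c_1y-y^2\le\theta_0 .
\]
By \eqref{zup} and $\frac{1+\lambda}2\ge\lambda^2$,
\[
\alpha_1\beta_1=(1+\lambda)c_1z-yz\le\frac{1-\lambda}2+(1+\lambda)\Big(c_1z-\frac{z^2}2\Big)\le1-\frac{1+\lambda}2(1-c_1^2)\le\theta_0 .
\]
Together these give
\begin{equation}\label{prod}
\alpha_1\beta_1T\le\theta_0 .
\end{equation}

Next, $\beta_0/\beta_1=(y+(1-\lambda)c_0)/z$. So \eqref{zlow} and \eqref{c0} yield
\[
T\le\max\Big\{1,\frac{c_0\sqrt{(n+1)^2-4s}}{n-1}\Big\}\le
\begin{cases}\big(\frac{n+1}{n-1}\big)^2\le\frac{25}9,&n\ge4,\\[2pt]\frac\pi2\sqrt{3+\lambda},&n=3.\end{cases}
\]

We now choose a constant $\theta_1\in(\theta_0,1]$ such that $\rho:=\theta_1/T$ satisfies $T-1\le n(1-\rho)$.
\begin{itemize}
\item If $n\ge4$, or if $n=3$ and $\lambda\le\frac35$, then $T\le n$, since $\frac\pi2\sqrt{3.6}<3$. We take $\theta_1=1$.
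\item If $n=3$ and $\lambda>\frac35$, then $T\le\pi$ and $\theta_0<1-\frac9{25}(1-\frac4{\pi^2})<\frac45$. We take $\theta_1=\frac45$. The required inequality is $T+\frac{12}{5T}\le4$. It holds at $T=1$ and at $T=\pi$, and hence in between by convexity.
\end{itemize}

Proposition \ref{key} and $\alpha_0\beta_1=1$ now give $R\mathcal B^{-1}R\ge\alpha_0\Pi+\alpha_0\rho(1-\Pi)$. Therefore
\[
p\,(R\mathcal B^{-1}R-\mathcal A)\ge p\,(\alpha_0\rho-\alpha_1)(1-\Pi).
\]
It remains to bound the coefficient. By \eqref{prod} and \eqref{asy},
\[
p\,(\alpha_0\rho-\alpha_1)\ge p\,\alpha_0\frac{\theta_1-\theta_0}{T}\gtrsim\frac{p^2}{1+p}.
\]
For small $p$ we use instead $p(\alpha_0\rho-\alpha_1)\ge-p\alpha_1=1-\lambda-\nu c_1p$. The two bounds together show that the coefficient is $\gtrsim1+p$.
\end{proof}

\section{Stability of the spinorial Hardy inequality}

For $\varphi\in H^{1/2}$ and $a\in\R^n$ put
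\[
\Delta_a:=\inf_{\phi\in\mathcal M_a}\|\varphi-\phi\|_{H^{1/2}},\qquad\phi_a(p):=\int\overline{e_a}\,\varphi_p\,\rd\omega\in\C^N .
\]
Since the elements of $\mathcal M_a$ are $f(p)e_a\xi$ in momentum space,
\begin{equation}\label{dist}
\Delta_a^2=\inf_{\xi\in\C^N}\int(1+p)|\phi_a-f\xi|^2\rd\tau+\int(1+p)\la\varphi_p,(1-\Pi_a)\varphi_p\ra\,\rd\tau .
\end{equation}
We denote the remainder in \eqref{schur} for $\ell=0$ and $w=f$ by
\[
\mathcal E(\phi):=\frac12\iint Q_0(p,q)f(p)f(q)\Big|\frac{\phi(p)}{f(p)}-\frac{\phi(q)}{f(q)}\Big|^2\rd\tau(p)\,\rd\tau(q).
\]
Both Theorem \ref{main} and Theorem \ref{eigen} rest on the following choice of lower component.

\begin{proposition}\label{lower}
For every $\mu$ and every $\varphi\in H^{1/2}$ there is $\chi\in H^{1/2}$ such that
\[
\|\chi\|_2\lesssim\|\varphi\|_2,\qquad\mathcal H_\lambda(\varphi,\chi)\gtrsim\int\Delta_a^2\,\rd\mu(a).
\]
\end{proposition}

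\begin{proof}
Apply \eqref{pw} to $\varphi(\cdot+a)$. For $\ell=0$ use \eqref{schur} with $w=f$. For $\ell\ge1$ use \eqref{schur} with $w=p^{-(n+1)/2}$, together with $Q_\ell\le Q_1$. This gives
\[
\int v(x-a)|\varphi|^2\,\rd x\le\int\Big\la\varphi_p,\Big(\frac{Q_0f}f\,\Pi_a+c_1p\,(1-\Pi_a)\Big)\varphi_p\Big\ra\rd\tau-\mathcal E(\phi_a).
\]
For any $\chi\in H^{1/2}$, use $w=p^{-(n+1)/2}$ for $\ell=0$ and $w=g$ for $\ell\ge1$. In the same way,
\[
\int v(x-a)|\chi|^2\,\rd x\le\int\Big\la\chi_p,\Big(c_0p\,\Pi_a+\frac{Q_1g}g\,(1-\Pi_a)\Big)\chi_p\Big\ra\rd\tau .
\]
Integrate both inequalities against $\mu$. By \eqref{ab1}, \eqref{ab2} and $\beta_0\Pi+\beta_1(1-\Pi)\le\mathcal B$, we obtain
\[
\mathcal H_\lambda(\varphi,\chi)\ge\int p\,\Big(2\la\chi_p,R\varphi_p\ra-\la\varphi_p,\mathcal A\varphi_p\ra-\la\chi_p,\mathcal B\chi_p\ra\Big)\rd\tau+\nu\int\mathcal E(\phi_a)\,\rd\mu(a).
\]

Now define $\chi$ by $\chi_p:=\mathcal B^{-1}R\varphi_p$. The operator $\mathcal B$ depends continuously on $p$, and $\mathcal B\ge\beta_1\ge h_0/m$ by \eqref{zlow}. So $\|\chi_p\|\lesssim\|\varphi_p\|$, which shows that $\chi\in H^{1/2}$ and $\|\chi\|_2\lesssim\|\varphi\|_2$. For this $\chi$ the expression in parentheses equals $\la\varphi_p,(R\mathcal B^{-1}R-\mathcal A)\varphi_p\ra$. Proposition \ref{shell} and $1-\Pi=\int(1-\Pi_a)\rd\mu(a)$ give
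\[
\mathcal H_\lambda(\varphi,\chi)\gtrsim\int\Big(\int(1+p)\la\varphi_p,(1-\Pi_a)\varphi_p\ra\,\rd\tau+\mathcal E(\phi_a)\Big)\rd\mu(a).
\]
By \eqref{dist} and Lemma \ref{poincare}, the integrand is $\gtrsim\Delta_a^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Denote the left-hand side of \eqref{hardy} by $\mathcal Q(\varphi)$. For $\chi\in C_c^\infty$ we have pointwise
\[
2\la\chi,\D\varphi\ra-(1+\lambda+\nu V)|\chi|^2\le\frac{|\D\varphi|^2}{1+\lambda+\nu V}.
\]
By density and the continuity of $\mathcal H_\lambda$,
\begin{equation}\label{HQ}
\mathcal H_\lambda(\varphi,\chi)\le\mathcal Q(\varphi)\qquad\text{for all }\chi\in H^{1/2}.
\end{equation}
So \eqref{hardy} follows from Proposition \ref{lower}.

If $\mathcal Q(\varphi)=0$ and $\varphi\ne0$, then $\varphi\in\mathcal M_a$ for $\mu$-almost every $a$. Since $\mathcal M_a\cap\mathcal M_b=\{0\}$ for $a\neq b$, the measure $\mu$ is a point mass. Conversely, for $\mu=\delta_0$ the equations \eqref{gs} give
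\[
\int\frac{|\D\varphi^0|^2}{1+\lambda+\nu v}=\la\chi^0,\D\varphi^0\ra=\la\D\chi^0,\varphi^0\ra=\int(\nu v-1+\lambda)|\varphi^0|^2,
\]
so $\mathcal Q(\varphi^0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{massless}]
Use $1+\lambda+\nu V\ge\nu(1+V)$ in \eqref{hardy} and let $\nu\to1$. This gives
\[
\int\frac{|\D\varphi|^2}{1+V}+\int|\varphi|^2\ge\int V|\varphi|^2 .
\]
The function $\varepsilon^{-1}V(x/\varepsilon)$ is again the potential of a probability measure. Applying the last inequality to it and to $\varphi(x/\varepsilon)$, we get
\[
\int\frac{|\D\varphi|^2}{\varepsilon+V}+\varepsilon\int|\varphi|^2\ge\int V|\varphi|^2 .
\]
Letting $\varepsilon\to0$ proves \eqref{hardy0}.

For $\mu=\delta_0$ and $\varphi=|x|^{-(n-1)/2}\psi(\log|x|)\xi$ with real $\psi\in C_c^\infty(\R)$, the quotient of the two sides of \eqref{hardy0} is $1+\frac{4}{(n-1)^2}\int\psi'^2/\int\psi^2$. Its infimum is $1$, so the constant is sharp.

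Finally, suppose $\D\varphi=W\varphi$ with $|W|\le\nu V$. Then $\D\varphi\in L^1_{\rm loc}$, and \eqref{hardy0} gives $\int V|\varphi|^2\le\nu^2\int V|\varphi|^2<\infty$. If $\nu<1$, this forces $\varphi=0$.
\end{proof}

\section{The lowest Dirac--Coulomb eigenvalue}

A spinor cannot be close to ground states with two different centres. The next lemma makes this quantitative. Put $d(a,b):=\min\{|a-b|,1\}^{\min\{2\gamma,2\}}$, and recall that $2\gamma=(n-1)\lambda$.

\begin{lemma}\label{two}
For all $\varphi\in H^{1/2}$ and $a,b\in\R^n$, we have $d(a,b)\|\varphi\|_2^2\lesssim\Delta_a^2+\Delta_b^2$.
\end{lemma}

\begin{proof}
Let $fe_a\xi_a$ and $fe_b\xi_b$ be the nearest points to $\varphi$ in $\mathcal M_a$ and $\mathcal M_b$, and let $\delta=|a-b|$. By the triangle inequality,
\begin{align*}
2(\Delta_a^2+\Delta_b^2)&\ge\int(1+p)f^2\big(|\xi_a|^2+|\xi_b|^2-2j_0(p\delta)\la\xi_a,\xi_b\ra\big)\rd\tau\\
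&\ge|\xi_a|^2\int(1+p)f^2\big(1-|j_0(p\delta)|\big)\rd\tau .
\end{align*}
We have $1-|j_0(r)|\gtrsim\min\{r,1\}^2$. Indeed, $j_0(r)=1-\frac{r^2}{2n}+O(r^4)$, $|j_0(r)|<1$ for $r>0$, and $j_0(r)\to0$ as $r\to\infty$. By \eqref{asy}, $(1+p)f^2\rd\tau\asymp p^{-1-2\gamma}\rd p$ for $p\ge1$.

Restricting to $1<p<2$ shows that the last integral is $\gtrsim\min\{\delta,1\}^2$. For $0<\delta\le1$, restricting to $1<p\delta<2$ shows that it is also $\gtrsim\delta^{2\gamma}$. Hence $d(a,b)|\xi_a|^2\lesssim\Delta_a^2+\Delta_b^2$. The lemma follows, because $\|\varphi\|_2^2\lesssim|\xi_a|^2+\Delta_a^2$ and $d\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Given $\varphi\ne0$, take $\chi$ from Proposition \ref{lower}. By Lemma \ref{two},
\[
\frac{\la\Psi,H\Psi\ra}{\|\Psi\|_2^2}-\lambda=\frac{\mathcal H_\lambda(\varphi,\chi)}{\|\varphi\|_2^2+\|\chi\|_2^2}\gtrsim\iint d(a,b)\,\rd\mu(a)\,\rd\mu(b).
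\]
This proves \eqref{eig}.

Next, let $(\varphi,\chi)\in H^{1/2}$ be an eigenfunction with eigenvalue $E>-1$. Then $\varphi\neq0$, since otherwise $(1+E+\nu V)\chi=0$. The function $\mathcal H_E(\varphi,\cdot)$ is concave and $\chi$ is a critical point of it. So $\mathcal H_E(\varphi,\chi')\le\mathcal H_E(\varphi,\chi)=0$ for all $\chi'$, and therefore $\lambda_1\le E$. By \eqref{gs} this applies to $E=\lambda$ when $\mu$ is a point mass. Together with \eqref{eig}, this settles the case of equality.

Finally, let $n=3$ and let $\mu$ be the uniform measure on the sphere of radius $\delta\le\frac12$ about the origin. Then $V=\min\{1/\delta,1/r\}$ with $r=|x|$, and $\iint d\,\rd\mu\,\rd\mu\asymp\delta^{2\lambda}$. Take $\varphi=u(\max\{r,\delta\})\xi$ with $|\xi|=1$. The equations \eqref{gs} imply
\[
r^2\Big(\frac{u'^2}{1+\lambda+\nu/r}+\Big(1-\lambda-\frac\nu r\Big)u^2\Big)=-(m\,r^2u^2)' .
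\]
Hence
\[
0\le\mathcal Q(\varphi)\le4\pi\big(m\delta^2+\tfrac13\delta^3\big)u(\delta)^2\lesssim\delta^{2\lambda}.
\]
Since $\|\varphi\|_2\gtrsim1$, inequality \eqref{HQ} gives $\lambda_1-\lambda\le\mathcal Q(\varphi)/\|\varphi\|_2^2\lesssim\delta^{2\lambda}$. So \eqref{eig} fails as $\delta\to0$ for any smaller exponent.
\end{proof}

\appendix
\section{A Poincar\'e inequality for the ground state form}

\begin{lemma}\label{poincare}
If $\int(1+p)|\phi|^2\rd\tau<\infty$, then
\[
\inf_{\xi\in\C^N}\int(1+p)|\phi-f\xi|^2\rd\tau\lesssim\mathcal E(\phi).
\]
\end{lemma}

\begin{proof}
Let $A_0=(0,1)$ and $A_j=(2^{j-1},2^j)$ for $j\ge1$. Let $\pi_j$ be the restriction of $\tau$ to $A_j$, normalized to have mass $1$. Put
\[
U=\phi/f,\qquad U_j=\int U\,\rd\pi_j,\qquad\varepsilon_j^2=\iint|U(p)-U(q)|^2\,\rd\pi_j(p)\,\rd\pi_{j+1}(q).
\]
We have $\tau(A_j)\asymp2^{jn}$. By \eqref{asy} and \eqref{Q}, $f\asymp2^{j(s-n)}$ on $A_j$ and $Q_0\gtrsim2^{j(1-n)}$ on $A_j\times A_{j+1}$. Since $1-n+2s=-2\gamma$,
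\[
\mathcal E(\phi)\gtrsim\sum_j4^{-\gamma j}\varepsilon_j^2,\qquad\int(1+p)|\phi-fU_0|^2\rd\tau\asymp\sum_j4^{-\gamma j}\|U-U_0\|_{L^2(\pi_j)}^2 .
\]
Jensen's inequality gives $|U_{j+1}-U_j|\le\varepsilon_j$ and $\|U-U_{j+1}\|_{L^2(\pi_j)}\le\varepsilon_j$. Hence $\|U-U_0\|_{L^2(\pi_j)}\le2\sum_{i\le j}\varepsilon_i$. Young's convolution inequality gives
\[
\sum_j4^{-\gamma j}\Big(\sum_{i\le j}\varepsilon_i\Big)^2\le(1-2^{-\gamma})^{-2}\sum_j4^{-\gamma j}\varepsilon_j^2,
\]
and the lemma follows with $\xi=U_0$.
\end{proof}

\end{document}
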